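\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsthm,latexsym,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\centerline{\bf THE LEVI PROBLEM FOR DOMAINS}
\centerline{\bf OVER COMPLEX TORI}

\vskip10pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

In \cite{KLY}, Kim, Levenberg and Yamaguchi used Robin functions to determine which smoothly bounded, relatively compact pseudoconvex domains in a complex Lie group or homogeneous space are Stein. They found that the only obstruction is the one seen in Grauert's example in a torus \cite{Gr}: a non-Stein domain is foliated by relatively compact orbits. The natural objects of the Levi problem, however, are {\it Riemann domains}, i.e., Hausdorff complex manifolds $D$ with a local biholomorphism $\pi:D\to M$, since analytic continuation produces these and gives no bound on the number of sheets. For such domains the following is known from the work of Hirschowitz \cite{H1,H2}; Gilligan, Miebach and Oeljeklaus \cite{GMO} extended the foliation theorem of \cite{KLY} to the same setting.

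\begin{theorem}\label{thm:known}
Let $D$ be a Riemann domain over a complex homogeneous manifold, and assume that $D$ has a continuous plurisubharmonic exhaustion function. If $D$ contains no relatively compact, nonconstant entire curve, then $D$ is Stein.
\end{theorem}

The hypothesis of an exhaustion function is global, whereas the hypothesis in the Levi problem is local. We call $D$ {\it locally Stein} if every point of $M$ has a neighborhood whose preimage in $D$ is Stein. This local condition suffices, for any number of sheets, when $M$ is $\C^n$ (Oka \cite{Ok}), a Stein manifold (Docquier and Grauert \cite{DG}), a projective space (Fujita \cite{Fu}, Takeuchi \cite{Ta}), or a Grassmannian or flag manifold (see \cite{H2,U,Ad}). Every compact K\"ahler homogeneous manifold is the product of a flag manifold and a complex torus \cite{BR}, so the basic remaining case is that of a torus. There the local condition gives an exhaustion function if the number of sheets is finite \cite{H1}. As far as we know, the general case has remained undecided. We refer to \cite{IMS} for a recent account of these methods.

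The purpose of this paper is to show that {\it the Levi problem has a negative answer over every complex torus of dimension at least two}, even for domains with smooth, strictly pseudoconvex boundary.

\begin{theorem}\label{thm:main}
Let $M=\C^n/\Gamma$, where $\Gamma$ is a discrete subgroup whose real span contains a two-dimensional complex subspace; for example, let $M$ be any complex torus of dimension $n\ge2$. Then there exist a connected Riemann domain $X$ over $M$, a $C^\infty$ strictly plurisubharmonic function $v$ on $X$, and a connected component $D$ of $\{v<0\}$ with the following properties.
\begin{enumerate}
\item $D$ is locally Stein over $M$; $dv\ne0$ on $\partial D$; and $\overline D$ is complete for the flat metric.
\item Every holomorphic map $\C\to D$ is constant. The holomorphic functions on $D$ separate points, and for each point of $\partial D$ one of them does not extend across that point.
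\item There are a compact set $K\subset D$ and a sequence $\{q_j\}\subset D$ with no accumulation point in $X$ such that
\begin{equation}\label{eqn:hull}
\varphi(q_j)\le\max_K\varphi,\qquad j=0,1,2,\ldots,
\end{equation}
for {\bf every} plurisubharmonic function $\varphi$ on $D$.
\end{enumerate}
In particular $D$ has no plurisubharmonic exhaustion function, is not holomorphically convex, and is not Stein.
\end{theorem}

Thus the following statements all fail for Riemann domains over a torus.
\begin{enumerate}
\item A locally Stein domain is Stein unless it contains a relatively compact entire curve (Theorem \ref{thm:known} with the local hypothesis).
\item A pseudoconvex domain with a strictly pseudoconvex boundary point is Stein (Michel's theorem \cite{Mi} for subdomains, reproved in \cite{KLY}).
\item A holomorphically separable domain of holomorphy is holomorphically convex (the theorem of Cartan, Thullen and Oka over $\C^n$).
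\end{enumerate}
The same failure occurs over every compact K\"ahler homogeneous manifold with $b_1\ge4$ (Corollary \ref{cor:kahler}).

The earlier examples of a similar kind use features which are absent here. The domain of Forn\ae ss \cite{Fo} is ramified. The domain of Diederich and Forn\ae ss \cite{DF} lies in a non-K\"ahler manifold. The example of C\oe ur\'e and Loeb \cite{CL} rests on a hyperbolic monodromy, and Kusakabe and Ohsawa \cite{KO} recently used it to obtain an unramified counterexample over a singular Stein space. In Theorem \ref{thm:main} the base is smooth, flat and K\"ahler, and its fundamental group is abelian.

The obstruction in our example is an infinite chain of holomorphic curves with boundary, in which the boundary of each curve lies in the hull of the preceding one. It recalls the infinite chains of compact curves which obstruct the holomorphic convexity of covering spaces (cf.\ \cite{Na}), although $D$ contains no compact curve. Each link is, up to a small error, a hyperbola with five holes whose two ends are closed up by large flat tori. We surround it by a pseudoconvex tube. Along one end of the hyperbola this tube splits into six branches. One branch is closed up by a torus, and the other five are attached to the five holes of the next, much larger, hyperbola.

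In section 2 we use boundary distances to construct strictly plurisubharmonic functions. Section 3 contains a gluing lemma for pseudoconvex domains. In section 4 we describe the tube, which is given by two explicit inequalities. In section 5 we assemble the chain, and in section 6 we prove Theorem \ref{thm:main}.

Throughout, $M=\C^n/\Gamma$ is as in Theorem \ref{thm:main}. We choose linear coordinates
$$(z,w,u)\in\C\times\C\times\C^{n-2}$$
such that the real span of $\Gamma$ contains the $(z,w)$-plane, and we give $M$ and all domains over $M$ the corresponding flat metric. If $n=2$, the variable $u$ and all conditions on it are to be omitted.

\section{Boundary distances.}

Let $\pi:X\to M$ be a connected, locally Stein Riemann domain. For $x\in X$ and a unit vector $a\in\C^n$, let $d_a(x)\in(0,\infty]$ be the radius of the largest disk on which the map $\zeta\mapsto\pi(x)+\zeta a$ lifts to $X$ with $0\mapsto x$. Let $d=\inf_a d_a$ be the boundary distance. The pull-back of $X$ to $\C^n$ is locally Stein, so its components are Stein by Oka's theorem. Consequently $-\log d$ and $-\log d_a$ are plurisubharmonic on $X$, or identically $-\infty$ (see \cite{Ok,DG,JP}). If $d$ is finite, it is continuous.

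We use the theorem of Richberg \cite{Ri} that a continuous strictly plurisubharmonic function on a complex manifold is majorized by a $C^\infty$ strictly plurisubharmonic function. The next lemma is a variant of an argument of Hirschowitz \cite{H1}.

\begin{lemma}\label{lem:strict}
Assume that $d_a\not\equiv\infty$ for every unit vector $a$. Then there is a $C^\infty$ strictly plurisubharmonic function $v_0$ on $X$ with $v_0\ge-\log d$.
\end{lemma}

\noindent{\bf Proof}. Fix $a$ and set $g=1/d_a$. Then $\log g$ is plurisubharmonic, $g\le1/d$, and $g>0$ almost everywhere. We claim that the positive measure $\partial_a\overline\partial_a(g^2)$ does not vanish on any open set. Otherwise, by Fubini's theorem, $g^2$ is positive and harmonic on some small disk in a complex line of direction $a$. On this disk $g$ is subharmonic, and it is also superharmonic, being a concave function of $g^2$. Since $g$ and $g^2$ are both harmonic, $g$ is constant there. This is impossible: if we move from the center of a maximal disk toward a point of its boundary at which the lift cannot be continued, then $d_a$ decreases.

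For $\varepsilon>0$, let $f$ be the convolution of $g^2$ with a smooth radial kernel of mass one which is supported in the closed $\varepsilon$-ball and is positive in its interior. Then $f$ is smooth and plurisubharmonic on $\{d>\varepsilon\}$, and its Levi form is positive in the direction $a$ at every point. Also $0\le f\le\varepsilon^{-2}$ on $\{d>2\varepsilon\}$. Take $A=\varepsilon^{-2}/\log(6/5)$ and set
$$
h=\max\{f,\ A\log(3\varepsilon/d)\}\ \ \hbox{on }\{d>2\varepsilon\},\qquad
h=A\log(3\varepsilon/d)\ \ \hbox{on }\{d<5\varepsilon/2\}.
$$
The two definitions agree where both apply. Thus $h\ge0$ is continuous and plurisubharmonic on $X$, and $h=f$ on $\{d>3\varepsilon\}$.

Given $x\in X$, take $\varepsilon<d(x)/3$. By the compactness of the unit sphere, a finite sum of such functions $h$, for different directions $a$, is smooth and strictly plurisubharmonic near $x$. A locally uniformly convergent series of these sums, with small positive coefficients, gives a continuous strictly plurisubharmonic function $\psi\ge0$ on $X$. We apply Richberg's theorem to $\psi+\max\{-\log d,0\}$. \hfill$\Box$

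\section{Gluing pseudoconvex domains.}

By a {\it block} we mean an open set $B$, pseudoconvex near each of its boundary points, in a covering space $Y=\C^n/\Gamma_0$ of $M$, where $\Gamma_0\subset\Gamma$.

Let $B\subset Y$ and $B'\subset Y'$ be two different blocks. Suppose we are given injective affine maps into $Y$ and into $Y'$, each defined on $\C^n$ or on $\{|\xi|<3\}\times\C^{n-1}$, whose compositions with the projections to $M$ agree. Here $\xi$ denotes the first coordinate of $\C^n$. We use these maps as common coordinates on $Y$ and $Y'$. A {\it joint} from $B$ to $B'$ consists of such coordinates together with two sets
$$E\subset B\cap\{|\xi|\ge1/2\},\qquad E'\subset B'\cap\{|\xi|\le2\},$$
called its {\it ends}, which satisfy the following conditions.
\begin{enumerate}
\item[(J1)] The set $E$ and its complement in $B\cap\{|\xi|\ge1/2\}$ have disjoint closures in $Y$. The set $E'$ and its complement in $B'\cap\{|\xi|\le2\}$ have disjoint closures in $Y'$.
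\item[(J2)] On $\{|\xi|=1/2\}$ we have $\overline E\subset E'$. On $\{|\xi|=2\}$ we have $\overline{E'}\subset E$.
\end{enumerate}
The {\it collar} of the joint is the open set
$$W=E\cap E'\cap\{1/2<|\xi|<2\}.$$
In $B$ we replace $E\cap\{|\xi|>1/2\}$ by $W$, and in $B'$ we replace $E'\cap\{|\xi|<2\}$ by $W$. If a block $B$ takes part in several joints, we do this for each of them, and we call the result the {\it body} $B^\circ$ of $B$.

\begin{lemma}\label{lem:glue}
Consider countably many blocks and joints. Assume that each block contains only finitely many ends, that these have pairwise disjoint closures, and that $|d\xi|\le1$ in the flat metric for each joint. Then the disjoint union of the bodies, with the two copies of each collar identified, is a locally Stein Riemann domain over $M$.
\end{lemma}

\noindent{\bf Proof}. The roles of $B$ and $B'$ in a joint are symmetric, so we describe $B^\circ$ near a point $x\in Y$ only for ends of the type $E$.

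If $x$ lies in the closure of no end, then $B^\circ=B$ near $x$. Suppose $x\in\overline E$. If $|\xi(x)|=1/2$, then $x\in E'$ by (J2), and again $B^\circ=B$ near $x$. If $1/2<|\xi(x)|<2$, then by (J1) the set $B^\circ$ is either empty near $x$ or equal to $B\cap B'$ near $x$. If $|\xi(x)|\ge2$, then $x\notin B^\circ$. Hence $B^\circ$ is open, and it is pseudoconvex near each boundary point which does not lie on one of the {\it cuts} $\overline W\cap\{|\xi|=2\}$.

Suppose that a sequence in $W$ converges in $B^\circ$ to a point outside $W$. Then $|\xi|=1/2$ at the limit, and the corresponding point of $\overline{E'}$ does not belong to $B'^\circ$. Thus the identification has closed graph, and the glued space $X$ is Hausdorff. The projections of the bodies define a local biholomorphism $\pi:X\to M$.

Let $\Delta\subset M$ be a ball of radius less than $1/8$ which is evenly covered by $\C^n$, and let $U$ be a component of $\pi^{-1}(\Delta)$. Suppose first that $U$ meets $W\cap\{|\xi|=1\}$ for some joint. On the component of $U\cap W$ through such a point we have $3/4<|\xi|<5/4$, because $|d\xi|\le1$. Since $W\cap\{3/4\le|\xi|\le5/4\}$ is closed in $X$, this component is all of $U$. Suppose next that $U$ meets none of the sets $W\cap\{|\xi|=1\}$. The complement of these sets in $X$ is the disjoint union of the open sets obtained from the bodies by deleting the far halves of their collars, and $U$ lies in one of them.

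In both cases $U$ lies in a single body $B^\circ\subset Y$, and its closure in $Y$ misses the cuts. It is a component of the intersection of $B^\circ$ with a ball of $Y$ lying over $\Delta$. Hence $U$ is a domain in $\C^n$ which is pseudoconvex near each boundary point, and so it is Stein. \hfill$\Box$

\section{The model domain.}

In this section $p$ runs over the fifth roots of unity. We set
$$
F=zw-1,\qquad Q=z^3-w^2,\qquad m_p=(p,1/p,0),\qquad\theta_p=-p^{-2}.
$$
The hyperbola $H=\{F=0,\ u=0\}$ meets $\{Q=0\}$ exactly at the five points $m_p$, and its slope $dw/dz$ at $m_p$ is $\theta_p$. The numbers $\theta_p$ are the five roots of $\theta^5=-1$. Together with $0$ they form a set of six points whose mutual distances are at least $1$.

Let $\alpha=13/20$. For $0\le\tau\le1/2$ and a small number $r>0$ we define
$$
G_\tau=F\prod_p(F-\tau\theta_pz^2)=F\,(F^5+\tau^5z^{10}),
$$
\begin{equation}\label{eqn:P}
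P_\tau=\bigl\{(z,w,u)\in\C^n:\ |G_\tau|<r^6|Q|^{6\alpha},\ \ |u|<|Q|\bigr\}.
\end{equation}
Note that $6\alpha=39/10$. The set $P_\tau$ is pseudoconvex, because it is the subset of $\{Q\ne0\}$ where the plurisubharmonic functions $\log|G_\tau|-6\alpha\log|Q|$ and $\log|u|-\log|Q|$ are less than given constants. It contains $H\setminus\{m_p\}_p$.

The number $r$ will be fixed, once and for all, so small that Lemmas \ref{lem:inlet}--\ref{lem:annulus} hold. In the proofs of these three lemmas the constants $c$, $C$ and those implied by $O(\cdot)$ are absolute.

We shall join $P_\tau$ to another domain of the same kind in coordinates $(\xi,\omega,y)\in\C\times\C\times\C^{n-2}$. For a given $p$ we write $\theta=\theta_p$ and
$$
\omega-\theta\xi=(5r)^\alpha\eta,\qquad Z=\{|\eta|\le|\xi|^{2/3},\ |y|\le|\xi|^2\}.
$$
The set $Z$ serves for comparison. What makes the gluing possible is that
\begin{equation}\label{eqn:exponents}
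13/20<2/3<7/10\qquad\hbox{and}\qquad1<2<3.
\end{equation}

We first consider the holes. Define
$$I_p(\xi,\omega,y)=m_p+(r\xi,\,r\omega,\,5ry),$$
and let the {\it inlet} $E'_p$ be the set of points of $I_p^{-1}(P_\tau)$ with $|\xi|\le2$ and $|\omega-\theta\xi|\le1$.

\begin{lemma}\label{lem:inlet}
If $r$ is small enough, there is $\tau_0\in(0,1/2)$ such that the following holds for $0<\tau\le\tau_0$. The inlet $E'_p$ satisfies {\rm (J1)}; on $\{|\xi|=1/2\}$ we have $Z\subset E'_p$; and on $\{|\xi|=2\}$ we have $\overline{E'_p}\subset{\rm int}\,Z$.
\end{lemma}

\noindent{\bf Proof}. On the box $|\xi|\le2$, $|\omega-\theta\xi|\le1$ we have
$$
F=r\,[\,p(\omega-\theta\xi)+r\xi\omega\,],\qquad
Q=r\,[\,5p^2\xi-2p^{-1}(\omega-\theta\xi)+O(r)\,].
$$
Take first $\tau=0$. The first inequality in (\ref{eqn:P}) then reads $|F|<r|Q|^\alpha$. Even with $\le$ in place of $<$, it forces $|\omega-\theta\xi|\le Cr^\alpha$. In this range the two inequalities in (\ref{eqn:P}) become
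$$
|p\eta+O(r^{1-\alpha})|<|p^2\xi+O(r^\alpha)|^\alpha,\qquad|y|<|p^2\xi+O(r^\alpha)|.
$$
As $r\to0$ they tend to $|\eta|<|\xi|^{13/20}$ and $|y|<|\xi|$. By (\ref{eqn:exponents}), for small $r$ the strict inequalities (\ref{eqn:P}) hold on $Z\cap\{|\xi|=1/2\}$. Moreover, every point of the box which satisfies the non-strict inequalities has $|\omega-\theta\xi|<1$, and it lies in ${\rm int}\,Z$ if $|\xi|=2$. With $r$ fixed, these statements persist for small $\tau>0$ by compactness. They imply the lemma. \hfill$\Box$

\smallskip
Next we consider the branches of $P_\tau$ along the lines $w=\tau\theta_pz$. For $\rho>0$ and $e\in\C^n$ define
$$O(\xi,\omega,y)=(\rho\xi,\,\tau\rho\,\omega,\,\rho^3y)+e.$$
We write $O_p$ for this map when it is used with the root $p$. The {\it outlet} $E_p$ is the set of points of $O_p^{-1}(P_\tau)$ with $|\xi|\ge1/2$ and $|\omega-\theta\xi|\le|\xi|/4$. We call $(\tau,\rho,e)$ {\it $\delta$-admissible} if
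\begin{equation}\label{eqn:adm}
0<\tau<\delta,\quad|e|<\delta,\quad|\lambda-1|<\delta,\qquad\hbox{where}\quad
\lambda=\frac{r^6\,\tau^{-6}\rho^{-3/10}}{5\,(5r)^\alpha}.
\end{equation}
Then $\rho$ is comparable to $\tau^{-20}$. In particular $\rho\to\infty$ and $\tau\rho\to\infty$ as $\delta\to0$.

\begin{lemma}\label{lem:outlet}
If $r$ is small enough, there is $\delta_0\in(0,1/2)$ such that the following holds for all $\delta_0$-admissible $(\tau,\rho,e)$. The outlet $E_p$ satisfies {\rm (J1)}; on $\{|\xi|=1/2\}$ we have $\overline{E_p}\subset{\rm int}\,Z$; and on $\{|\xi|=2\}$ we have $Z\subset E_p$. In the coordinates $(z,w,u)$,
\begin{equation}\label{eqn:cone}
|z|\ge\rho/3,\qquad|w-\tau\theta_pz|\le\tau|z|/3,\qquad|w|>2\qquad\hbox{on}\ \ \overline{E_p}.
\end{equation}
\end{lemma}

\noindent{\bf Proof}. The vector $e$ only produces a translation in $(\xi,\omega,y)$ which tends to $0$ with $\delta$. So we first take $e=0$. Set $\kappa=1/(\tau\rho^2)$ and $\kappa'=\tau^2/\rho$; both tend to $0$ with $\delta$. The inequalities (\ref{eqn:P}) become
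$$
\prod_{\theta'}|\xi(\omega-\theta'\xi)-\kappa|<5(5r)^\alpha\lambda\,|\xi^3-\kappa'\omega^2|^{39/10},\qquad|y|<|\xi^3-\kappa'\omega^2|,
$$
where $\theta'$ runs over $0$ and the five roots of $\theta'^5=-1$.

On the larger cone $|\xi|\ge1/3$, $|\omega-\theta\xi|\le|\xi|/3$, each of the five factors with $\theta'\ne\theta$ is at least $c|\xi|^2$. Hence the first inequality, even with $\le$, forces
$$|\omega-\theta\xi|\le Cr^\alpha|\xi|^{7/10}+3\kappa<|\xi|/8$$
for small $r$ and $\delta$. Therefore $\overline{P_\tau}$ misses the lateral boundary $\{|\xi|\ge1/2,\ |\omega-\theta\xi|=|\xi|/4\}$, and it still does so after a small translation. This proves (J1).

On $1/2\le|\xi|\le2$ the inequalities tend, as $\delta\to0$, to
$$|\omega(\omega^5+\xi^5)|<5(5r)^\alpha|\xi|^{57/10},\qquad|y|<|\xi|^3 .$$
For $|\omega-\theta\xi|\le Cr^\alpha$ we have $\omega(\omega^5+\xi^5)=-5\xi^5(5r)^\alpha\eta\,(1+O(r^\alpha))$. So the first limit inequality reads $|\eta|\,(1+O(r^\alpha))<|\xi|^{7/10}$. By (\ref{eqn:exponents}), the two assertions about $Z$ hold if we take first $r$ and then $\delta_0$ small. Finally, (\ref{eqn:cone}) follows from the definition of $E_p$, since $\tau\rho\to\infty$. \hfill$\Box$

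\smallskip
Over $|\xi|\le2$ the curve $I_p^{-1}(H)$ is a graph
\begin{equation}\label{eqn:graph}
\omega=\theta\xi+O(r|\xi|^2),\qquad y=0 .
\end{equation}
The next lemma says that, when an inlet is joined to an outlet, this curve continues deep into the domain which contains the outlet.

\begin{lemma}\label{lem:annulus}
If $r$ is small enough, there is $R_*\ge10$ with the following property. If $(\tau,\rho,e)$ is $\delta_0$-admissible and $R_*\le R\le\rho/4$, then $O_p$ maps the annulus $I_p^{-1}(H)\cap\{R/\rho\le|\xi|\le2\}$ into $P_\tau$.
\end{lemma}

\noindent{\bf Proof}. At a point $(z,w,u)$ of the image we have $|u|\le1$ and $R/2\le\rho|\xi|/2\le|z|\le3\rho$. By (\ref{eqn:graph}),
$$|w-\tau\theta z|\le C\,(1+\tau r|z|^2/\rho).$$
Hence the factor $F-\tau\theta z^2=z(w-\tau\theta z)-1$ of $G_\tau$ has modulus at most $C(|z|+\tau r|z|^3/\rho)$. Each of the other five factors has modulus at most $C(|z|+\tau|z|^2)$. By (\ref{eqn:adm}) we have $\tau^6\rho^{3/10}\le r^{6-\alpha}$, and therefore
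$$
|G_\tau|\le C|z|^{11}+C\tau^6r|z|^{13}/\rho\le C\,(R^{-7/10}+r^{7-\alpha})\,|z|^{117/10}.
$$
On the other hand $|w|\le C|z|$, so $|Q|\ge|z|^3/2>|u|$ for large $R$, and $r^6|Q|^{6\alpha}\ge cr^6|z|^{117/10}$. Since $7-\alpha>6$, it suffices to take $r$ small and then $R_*$ large. \hfill$\Box$

\smallskip
From now on $r$ is fixed. We also take it so small that $r<1/10$ and that the graph (\ref{eqn:graph}) satisfies $|\omega-\theta\xi|\le|\xi|/10$.

For $\tau>0$ the domain $P_\tau$ has two further ends, along the $z$-axis and the $w$-axis. We treat them together, with the following notation.
$$
\begin{array}{l|c|c|c|c}
 & t & (x_1,x_2) & \hbox{region} & (b,\mu,\nu)\\ \hline
\hbox{first end} & z & (w,u) & |w|\le\tau|z|/4 & (r^6\tau^{-5},\ 7/10,\ 3)\\
\hbox{second end} & w & (z,u) & |z|\le|w| & (r,\ 3/10,\ 2)
\end{array}
$$
For $N>0$, the {\it axial end} $E(N)$ is the set of points of $P_\tau$ in the indicated region with $|t|\ge N/2$.

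\begin{lemma}\label{lem:axial}
Fix $0<\tau\le1/2$ and $k>1$. For all large $N$, the set $E(N)$ satisfies {\rm (J1)} with $\xi=t/N$, and on $\{|t|\ge N/2\}$ we have
$$
\{k|x_1|\le b|t|^\mu,\ k|x_2|\le|t|^\nu\}\subset E(N),\qquad
\overline{E(N)}\subset\{|x_1|<kb|t|^\mu,\ |x_2|<k|t|^\nu\}.
$$
\end{lemma}

\noindent{\bf Proof}. Here constants may depend on $r$ and $\tau$. In the first region, for large $|z|$, we have $|F-\tau\theta_pz^2|\ge\tau|z|^2/2$ and $|Q|\le2|z|^3$. Thus $|w|\le C|z|^{7/10}$ on $\overline{P_\tau}$. In this range
$$G_\tau=(zw-1)\,\tau^5z^{10}(1+o(1)),\qquad Q=z^3(1+o(1)).$$

In the second region each of the six factors $z(w-\tau\theta'z)-1$ of $G_\tau$ has modulus at least $|zw|/2-1$. So at points of $\overline{P_\tau}$ with $|z|\ge1$ and $|w|$ large,
$$|zw|^6\le C\,(|z|^{117/10}+|w|^{78/10}).$$
Since $|z|^{117/10}\le|zw|^6|w|^{-3/10}$, this gives $|z|\le C|w|^{3/10}$. In this range each factor equals $zw(1+o(1))-1$, and $Q=-w^2(1+o(1))$.

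In both cases $\overline{P_\tau}$ misses the lateral boundary of the region for large $|t|$, which gives (J1). Substituting the asymptotic formulas in (\ref{eqn:P}) gives the two inclusions. \hfill$\Box$

\smallskip
Finally we describe a thin set around $H$ which will lie in the hull of $K$. The function $\ell=z+w-2\cos(2\pi/5)$ vanishes on $H$ only at two of the points $m_p$. With $s=1/(8n)$, and for $0<a\le r$ and $\varepsilon>0$, we set
$$
\Sigma(\varepsilon,a)=\bigl\{\,|F|\le\varepsilon|\ell|^{1-s},\ \ |u|\,|\ell|^s\le\varepsilon,\ \ |z-p|\ge a\ \hbox{for all}\ p\,\bigr\}.
$$
On this set $\ell\ne0$. For $\varepsilon\le1/10$ we have $|zw|\le1+(2+|z|+|w|)/10$ there, and hence
\begin{equation}\label{eqn:min}
\min\{|z|,|w|\}\le2\qquad\hbox{on}\ \ \Sigma(\varepsilon,a).
\end{equation}
The same inequality bounds $w$ when $1/2\le|z|\le2$. On each set where $z$ and $w$ are bounded, $\Sigma(\varepsilon,a)$ shrinks to $H\cap\{|z-p|\ge a\ \hbox{for all}\ p\}$ as $\varepsilon\to0$.

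\begin{lemma}\label{lem:core}
Fix $a$. If $\varepsilon$ is small enough, then $\Sigma(\varepsilon,a)\subset P_\tau$ for all $\tau\le1/2$. Moreover, each point of $\Sigma(\varepsilon,a)$ with $|z-p|>a$ for all $p$ is the center of a nonconstant holomorphic disk in $\Sigma(\varepsilon,a)$.
\end{lemma}

\noindent{\bf Proof}. We have $|G_\tau|\le|F|\,(|F|^5+|z|^{10})$. Let $\varepsilon\le1/10$ and use (\ref{eqn:min}). If $|z|$ is large, then $|G_\tau|\le C|z|^{11}$ and $|Q|\ge|z|^3/2$. If $|w|$ is large, then $|G_\tau|\le C|w|^6$ and $|Q|\ge|w|^2/2$. In both cases $|u|\le1$. Since $11<117/10$ and $6<78/10$, the inequalities (\ref{eqn:P}) hold when $\max\{|z|,|w|\}$ exceeds a bound independent of $\varepsilon$ and $\tau$. On the remaining part they hold for small $\varepsilon$, because this part shrinks to a compact set on which $F=0$, $u=0$ and $Q\ne0$.

For the last assertion, choose a local branch of $\ell^s$. The level set of the $n-1$ holomorphic functions $F\ell^{s-1}$ and $u\ell^s$ through the given point has positive dimension, and near this point it lies in $\Sigma(\varepsilon,a)$. \hfill$\Box$

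\section{Construction of the chain.}

\begin{proposition}\label{prop:chain}
There exist a connected, locally Stein Riemann domain $X$ over $M$, compact sets $K\subset T_0\subset T_1\subset\cdots\subset X$, and points $q_j\in T_j$ such that:
\begin{enumerate}
\item[(a)] each point of $T_j\setminus K$ is the center of a nonconstant holomorphic disk contained in $T_j$;
\item[(b)] the points $q_j$ lie in one connected subset of $\bigcup_jT_j$ and have no accumulation point in $X$;
\item[(c)] $d_a\not\equiv\infty$ on $X$ for every unit vector $a$.
\end{enumerate}
\end{proposition}

\noindent{\bf Proof}. We construct blocks $P^j=P_{\tau_j}$, $j=0,1,\ldots$, each lying in its own copy of $\C^n$. This copy is mapped to $M$ by $x\mapsto A_jx$ mod $\Gamma$, where $A_j$ is a diagonal matrix with entries $\ge1$. We set $\Gamma_j=A_j^{-1}\Gamma$. Its real span $\R\Gamma_j$ contains the $(z,w)$-plane, and $\R\Gamma_j/\Gamma_j$ is a compact real torus of dimension at most $2n$. We use two classical facts about this torus.
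\begin{enumerate}
\item[(A1)] Given finitely many vectors in $\R\Gamma_j$ and $\delta>0$, the set of real $L$ for which their multiples by $L$ all lie within $\delta$ of $\Gamma_j$ has bounded gaps. This is recurrence in a compact group.
\item[(A2)] Given two vectors in $\R\Gamma_j$, there are a constant $C$ and infinitely many positive integers $N$ for which their multiples by $N$ both lie within $CN^{-1/(4n)}=CN^{-2s}$ of $\Gamma_j$. This is Dirichlet's theorem on simultaneous approximation.
\end{enumerate}

At the beginning of stage $j$ we are given $A_j$, and numbers $a_j\le r$ and $\varepsilon_j\le1/10$ for which Lemma \ref{lem:core} holds. We start with $A_0$ the identity, $a_0=r$ and $\varepsilon_0$ small. The first three steps make up stage $j$.

\smallskip
{\it $1^{st}$ step.\ Choice of $\tau_j$, and the five joints from $P^j$ to $P^{j+1}$.}

\smallskip
Choose $R\ge R_*$ so large that the compact set
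$$C_j=\{|z|=R,\ \ zw\in[0,1],\ \ u=0\},$$
on which $|F|\le1$, lies in the interior of $\Sigma(\varepsilon_j,a_j)$. Choose $\beta\in(0,1)$ such that the closed $\beta$-neighborhood of $C_j$ also lies in this interior.

Let $\delta\le\min\{\delta_0,\tau_0\}$ be small. For positive numbers $L_1,L_2$ we set
$$\rho=rL_1,\qquad\tau=L_2/L_1,\qquad\Theta(z,w,u)=\bigl(L_1z,\ L_2w,\ \rho^3u/(5r)\bigr).$$
The number $\lambda$ in (\ref{eqn:adm}) is a constant multiple of $L_1^{57/10}L_2^{-6}$. So $\lambda=1$ if and only if $L_2$ is a certain constant multiple of $L_1^{19/20}$. By (A1), choose $L_1$ very large such that the five vectors $(L_1p,0,0)$ lie within $\delta/2$ of $\Gamma_j$. Again by (A1), choose $L_2$ within a bounded distance of the value which gives $\lambda=1$, such that the five vectors $(0,L_2/p,0)$ lie within $\delta/2$ of $\Gamma_j$. Then there are $\gamma_p\in\Gamma_j$ for which
$$e_p=\Theta m_p-\gamma_p$$
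satisfies $|e_p|<\delta$. If $L_1$ is large enough, each $(\tau,\rho,e_p)$ is $\delta$-admissible, $\rho\ge4R$, and the entries of $\Theta$ are $\ge1$. We set
$$\tau_j=\tau,\qquad A_{j+1}=A_j\Theta,\qquad a_{j+1}=rR/\rho .$$

Let $O_p$ be formed with $e=e_p$. Then $O_p=\Theta I_p-\gamma_p$. Hence the coordinates $O_p$ for $P^j$ and $I_p$ for $P^{j+1}$ have the same projection to $M$. Whatever value $\tau_{j+1}\le\tau_0$ is chosen at the next stage, Lemmas \ref{lem:inlet} and \ref{lem:outlet} show that the outlet $E_p$ of $P^j$ and the inlet $E'_p$ of $P^{j+1}$ satisfy (J1) and (J2). Thus they form a joint.

By (\ref{eqn:graph}), the map $O_pI_p^{-1}$ sends the circle $H\cap\{|z-p|=a_{j+1}\}$ to a curve within $2\tau R+\delta$ of the circle $\{(z,0,0):|z|=R\}\subset C_j$. We take $\delta$ so small that $2\tau R+\delta<\beta/2$.

\smallskip
{\it $2^{nd}$ step.\ Choice of $\varepsilon_{j+1}$.}

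\smallskip
As $\varepsilon\to0$, the compact set $S_p=\Sigma(\varepsilon,a_{j+1})\cap\{|z-p|\le2r\}$ shrinks to the annulus in $H$ considered in Lemma \ref{lem:annulus}. We may therefore choose $\varepsilon=\varepsilon_{j+1}\le1/10$ so small that Lemma \ref{lem:core} holds for $(\varepsilon_{j+1},a_{j+1})$ and, for each $p$:
\begin{enumerate}
\item[(i)] $|\omega-\theta_p\xi|\le|\xi|/8$ on $I_p^{-1}(S_p)$;
\item[(ii)] $O_pI_p^{-1}(S_p)\subset P^j$;
\item[(iii)] $O_pI_p^{-1}$ maps $S_p\cap\{|z-p|=a_{j+1}\}$ into the $\beta$-neighborhood of $C_j$.
\end{enumerate}

\smallskip
{\it $3^{rd}$ step.\ Closing the two axial ends of $P^j$.}

\smallskip
We treat each of the two ends in the notation of Lemma \ref{lem:axial}, and write $x=(x_1,x_2)$. By (A2) there are arbitrarily large $N$ and elements $(\lambda_1,\gamma_1')$, $(\lambda_2,\gamma_2')$ of $\Gamma_j$ which, in the coordinates $(t,x)$, lie within $CN^{-2s}$ of $(10N,0)$ and $(10iN,0)$ respectively. Let $Y$ be the quotient of $\C^n$ by the group which they generate. Let $\Lambda=\Z\lambda_1+\Z\lambda_2$, and let $\zeta_\Lambda$ be its Weierstrass zeta function. By Legendre's relation there are unique vectors $c_1,c_2\in\C^{n-1}$ such that
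$$h(t)=c_1t+c_2\,\zeta_\Lambda(t)\qquad\hbox{satisfies}\qquad h(t+\lambda_k)=h(t)+\gamma_k',\quad k=1,2 .$$
The function $h$ depends linearly on $(\gamma_1',\gamma_2')$, and $\Lambda/N$ tends to $10\,\Z[i]$. After the substitution $t=N\xi$, it follows that
\begin{equation}\label{eqn:h}
|h(t)|\le CN^{-2s}\qquad\hbox{for}\ \ N/2\le|t|\le2N .
\end{equation}
The map $\Phi=(\Phi_1,\Phi_2)=x-h(t)$ is well defined and holomorphic on $Y\cap\{t\notin\Lambda\}$. We define the {\it cap}
$$B=\{t\notin\Lambda,\ \ |\Phi_1|<bN^\mu,\ \ |\Phi_2|<N^\nu\}\subset Y .$$
It is a block. Put $\xi=t/N$, and let $E'$ be the part of $B$ over $|t|\le2N$. Since $\mu,\nu>0$, Lemma \ref{lem:axial} and (\ref{eqn:h}) show that $E(N)$ and $E'$ form a joint from $P^j$ to $B$ when $N$ is large.

Inside the cap we consider the compact set
$$\Sigma^B=\{|\Phi_1|\le\varepsilon_jN^{-s},\ \ |\Phi_2|\le\varepsilon_jN^{-s},\ \ {\rm dist}(t,\Lambda)\ge2N/3\}.$$
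For $|t|$ comparable to $N$ and $x$ bounded we have $\ell=t\,(1+o(1))$. So in this range $\Sigma(\varepsilon_j,a_j)$ is given by
$$|x_1-1/t|\le\varepsilon_j|t|^{-s}(1+o(1)),\qquad|x_2|\le\varepsilon_j|t|^{-s}(1+o(1)).$$
Both $1/t$ and $h(t)$ are $o(N^{-s})$. Hence, for large $N$, and for $x$ bounded,
\begin{equation}\label{eqn:cross}
\Sigma(\varepsilon_j,a_j)\subset\Sigma^B\ \ \hbox{on}\ \{|t|=3N/2\},\qquad
\Sigma^B\subset\Sigma(\varepsilon_j,a_j)\ \ \hbox{on}\ \{|t|=2N/3\}.
\end{equation}
Over $N/2<|t|<2N$ both sets lie in the collar of the joint. We fix such an $N>10\rho$. We denote it by $N_j$ for the first end and by $N_j'$ for the second, and we write $\Sigma_j'$ and $\Sigma_j''$ for the two sets $\Sigma^B$. We also define the compact set
$$\Sigma_j=\Sigma(\varepsilon_j,a_j)\cap\{|z|\le3N_j/2,\ \ |w|\le3N_j'/2\}.$$
This completes stage $j$.

\smallskip
{\it $4^{th}$ step.\ The domain $X$.}

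\smallskip
The block $P^j$ has five outlets, two axial ends and, if $j\ge1$, five inlets. No joint is attached near the points $m_p$ of $P^0$. The inlets lie in disjoint small neighborhoods of the points $m_p$. The outlets satisfy (\ref{eqn:cone}), and the axial ends lie far out in the regions $|w|\le\tau_j|z|/4$ and $|z|\le|w|$. So all these ends have pairwise disjoint closures. Each cap has only one end. For every joint, $\xi$ is, up to an additive constant, one of the original coordinates $z,w$ of $\C^n$ divided by a number $\ge1$. Lemma \ref{lem:glue} thus yields a locally Stein Riemann domain $X^*$ over $M$. We shall take for $X$ one of its components.

\smallskip
{\it $5^{th}$ step.\ The sets $T_j$, and property {\rm (a)}.}

\smallskip
By Lemma \ref{lem:core}, $\Sigma_j\subset P^j$. By (\ref{eqn:min}) and (\ref{eqn:cone}) it misses the outlets of $P^j$. By the $3^{rd}$ step it meets the axial ends only in their collars or on $|t|=N/2$. So $\Sigma_0$ lies in the body of $P^0$.

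For $j\ge1$, consider the part of $\Sigma_j$ near $m_p$ in the coordinates $I_p$. By (i) and (ii), its points with $1/2<|\xi|<2$ lie in the collar of the corresponding joint. Its points with $|\xi|\le1/2$ are sent by $O_pI_p^{-1}$ into $P^{j-1}$. With $R$ and $\rho$ taken from stage $j-1$, their images satisfy $R/2\le|z|\le\rho$. By (i), these images lie in none of the other ends of $P^{j-1}$, and so they belong to the body of $P^{j-1}$.

We thus obtain a map from $\Sigma_j$ to $X^*$ which is holomorphic and locally injective on a neighborhood of $\Sigma_j$. It is the inclusion into the body of $P^j$ where $|z-p|>r/2$ for all $p$, and it is the map $O_pI_p^{-1}$ into the body of $P^{j-1}$ where $|z-p|<2r$. We denote the image by $\Sigma_j$ as well. The sets $\Sigma_j'$ and $\Sigma_j''$ lie in the bodies of the caps. Define
$$T_j=\bigcup_{i\le j}(\Sigma_i\cup\Sigma_i'\cup\Sigma_i''),\qquad K=\bigcup_p\ \Sigma_0\cap\{|z-p|=a_0\}.$$

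Call a point of $\Sigma_i$ {\it regular} if $|z-p|>a_i$ for all $p$, $|z|<3N_i/2$ and $|w|<3N_i'/2$. Call a point of a set $\Sigma^B$ regular if ${\rm dist}(t,\Lambda)>2N/3$. Each regular point is the center of a nonconstant holomorphic disk in the same set. For $\Sigma_i$ this follows from Lemma \ref{lem:core}, and for $\Sigma^B$ we take a level set of $\Phi$. The remaining points are accounted for as follows.
\begin{itemize}
\item By (\ref{eqn:cross}), a point of $\Sigma_i$ with $|z|=3N_i/2$ or $|w|=3N_i'/2$ is a regular point of $\Sigma_i'$ or $\Sigma_i''$.
\item By (\ref{eqn:cross}), a non-regular point of $\Sigma_i'$ or $\Sigma_i''$ is a regular point of $\Sigma_i$.
\item By (iii), a point of $\Sigma_i$ with $|z-p|=a_i$ and $i\ge1$ is a regular point of $\Sigma_{i-1}$.
\end{itemize}
Only the points of $K$ are left. This proves (a).

\smallskip
{\it $6^{th}$ step.\ Properties {\rm (b)} and {\rm (c)}.}

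\smallskip
Let $q_j$ be the point $(-1,-1,0)$ of $P^j$. It lies on the connected curve $H_j=H\cap\Sigma_j$. The curves $H_j$ and $H_{j+1}$ both meet the $\beta$-neighborhood of $C_j$, which is a connected subset of $\Sigma_j$. So all the $q_j$ lie in one connected subset of $\bigcup_jT_j$. Let $X$ be the component of $X^*$ which contains this subset. We replace $K$ and $T_j$ by their intersections with $X$; this preserves (a). The point $q_j$ belongs to the body of $P^j$ and to no other body. Since a compact subset of $X$ is covered by finitely many bodies, (b) follows.

To prove (c), suppose that $d_a\equiv\infty$. Let $V$ be a small ball about $m_1=(1,1,0)$ whose closure misses all the ends of $P^0$. Then $P^0\cap\overline V$ is closed in $X^*$. If $x\in H\cap V$ and $x\ne m_1$, then $x\in X$ and the whole line $x+\C a$ lifts to $X$. Hence $(x+\C a)\cap V\subset P^0$. Letting $x\to m_1$, we obtain
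$$|G_{\tau_0'}|\le r^6|Q|^{39/10},\qquad|u|\le|Q|\qquad\hbox{at}\ \ m_1+\zeta a\ \ \hbox{for small}\ \zeta,$$
where $\tau_0'>0$ denotes the parameter of $P^0$. If the $(z,w)$-component of $a$ vanishes, then $Q=0$ and $u\ne0$ for $\zeta\ne0$, which contradicts the second inequality. Otherwise $F$ restricts to a nonzero polynomial in $\zeta$ of degree at most two, while $G_{\tau_0'}/F$ does not vanish at $m_1$. So $|G_{\tau_0'}|\ge c|\zeta|^2$ for small $\zeta$. Since $Q=O(|\zeta|)$, this contradicts the first inequality. \hfill$\Box$

\section{Proof of the main theorem.}

We use the following form of the $L^2$ estimate \cite{De}. Let $D$ be a Riemann domain over $M$ which admits a complete K\"ahler metric, and let $dV$ be the flat volume element. Let $\phi$ be a smooth function on $D$ with $i\partial\overline\partial\phi\ge\chi$ for a positive $(1,1)$ form $\chi$. Then for every $\overline\partial$-closed $(0,1)$ form $g$ for which the right-hand side below is finite, there is a function $f$ with $\overline\partial f=g$ and
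\begin{equation}\label{eqn:L2}
\int_D|f|^2e^{-\phi}\,dV\le\int_D|g|^2_\chi\,e^{-\phi}\,dV .
\end{equation}
This is the estimate for $(n,1)$ forms, the canonical bundle being trivial.

\smallskip
\noindent{\bf Proof of Theorem \ref{thm:main}}. Take $X$, $K$, $T_j$ and $q_j$ from Proposition \ref{prop:chain}. By (c) and Lemma \ref{lem:strict}, there is a smooth strictly plurisubharmonic function $v_0\ge-\log d$ on $X$.

\smallskip
{\it $1^{st}$ step.\ If $T$ is an open and closed subset of $T_j$ and $\varphi$ is plurisubharmonic near $T$, then $\max_T\varphi=\max_{K\cap T}\varphi$.}

\smallskip
We may assume that $\varphi\not\equiv-\infty$ on $T$. For $\varepsilon>0$ the function $\varphi+\varepsilon v_0$ attains its maximum over $T$ at some point. If this point were not in $K$, then by (a) the function would be constant on a nonconstant holomorphic disk. This is impossible, since $v_0$ is strictly plurisubharmonic. Now let $\varepsilon\to0$.

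\smallskip
{\it $2^{nd}$ step.\ Properties 1 and 3.}

\smallskip
Choose a regular value $c>\max_Kv_0$ of $v_0$, and set $v=v_0-c$. By the $1^{st}$ step, $v<0$ on every $T_j$. By (b), all the $q_j$ lie in one component $D$ of $\{v<0\}$. The set $T_j\cap D$ is open and closed in $T_j$. So the $1^{st}$ step gives (\ref{eqn:hull}), with the compact set $K\cap D$ in place of $K$. This proves 3.

On $\overline D$ we have $d\ge e^{-c}$, so $\overline D$ is complete. Over a small ball of $M$, the domain $D$ is a union of components of a sublevel set of a plurisubharmonic function on a Stein manifold. Hence $D$ is locally Stein. This proves 1.

\smallskip
{\it $3^{rd}$ step.\ Property 2.}

\smallskip
If $f:\C\to D$ is holomorphic, then $v\circ f$ is a negative subharmonic function on $\C$, and so it is constant. Since $v$ is strictly plurisubharmonic, $f$ is constant.

The sum of the flat metric and $i\partial\overline\partial(-\log(-v))$ is a complete K\"ahler metric on $D$. Indeed, a path of finite length converges in $\overline D$, and $\log(-v)$ stays bounded along it. So (\ref{eqn:L2}) applies, and we take $\chi=i\partial\overline\partial v$.

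Let $x_1\ne x_2$ be points of $D$. Let $\sigma_1,\sigma_2$ be cut-off functions supported in disjoint coordinate balls in $D$, with $\sigma_k=1$ near $x_k$. For $A$ large and all $0<\varepsilon\le1$, the weight
$$\phi=Av+n\sum_{k=1}^2\sigma_k\log(|x-x_k|^2+\varepsilon)$$
satisfies $i\partial\overline\partial\phi\ge\chi$. We solve $\overline\partial f=\overline\partial\sigma_1$ with the bound (\ref{eqn:L2}), which is uniform in $\varepsilon$, and pass to a weak limit as $\varepsilon\to0$. The limit $f$ is holomorphic near $x_1$ and $x_2$, and $|f|^2|x-x_k|^{-2n}$ is integrable near $x_k$. Hence $f(x_1)=f(x_2)=0$, and the holomorphic function $\sigma_1-f$ separates $x_1$ from $x_2$.

Finally let $x_0\in\partial D$, and let $L$ be the Levi polynomial of $v$ at $x_0$. In a small ball about $x_0$, the only zero of $L$ on $\overline D$ is $x_0$. Let $\sigma$ be a cut-off function supported in this ball, with $\sigma=1$ near $x_0$. The form $g=\overline\partial(\sigma L^{-n})$ is bounded on $D$ and is supported in a compact subset of $X$. We solve $\overline\partial f=g$ with $\phi=v$. Since $|L|\le C|x-x_0|$, the function $L^{-n}$ is not square integrable on $D$ near $x_0$, whereas $f$ is. So the holomorphic function $\sigma L^{-n}-f$ is unbounded near $x_0$. \hfill$\Box$

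\begin{corollary}\label{cor:kahler}
Let $N$ be a compact K\"ahler homogeneous manifold with $b_1(N)\ge4$. Then there is a connected, locally Stein Riemann domain over $N$ which is holomorphically separable and contains no relatively compact, nonconstant entire curve, but which has no plurisubharmonic exhaustion function.
\end{corollary}

\noindent{\bf Proof}. By \cite{BR}, $N=M\times{\cal F}$, where $M$ is a torus of dimension $b_1(N)/2\ge2$ and ${\cal F}$ is a flag manifold, possibly a point. The open cell $\C^m\subset{\cal F}$ is the complement of a hypersurface, so it is locally Stein over ${\cal F}$. We take $D\times\C^m$, with $D$ as in Theorem \ref{thm:main}. \hfill$\Box$

\begin{remark}\ {\rm
The pull-back of $D$ to $\C^n$ is Stein by Oka's theorem, and $\Gamma$ acts on it freely and properly discontinuously with quotient $D$. Thus an abelian group of translations can destroy holomorphic convexity without creating any compact curve or Levi flat boundary piece. By (\ref{eqn:hull}), every plurisubharmonic function on $D$ is bounded above along $\{q_j\}$. Hence no Robin function, and no other plurisubharmonic function, can take over the role which the exhaustion function plays in \cite{KLY}.}
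\end{remark}

\begin{remark}\ {\rm
If the real span of $\Gamma$ contains no complex line, then $\C^n/\Gamma$ is Stein, and every locally Stein Riemann domain over it is Stein by \cite{DG}. Theorem \ref{thm:main} covers the case where the largest complex subspace of this span has dimension at least two. We have not decided the case where it has dimension one and $n\ge2$. Nor have we decided the case of the product of an elliptic curve with a flag manifold. Our construction needs two independent complex directions, one for each end of the hyperbola.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ad} K. Adachi, Le probl\`eme de Levi pour les fibr\'es grassmanniens et les vari\'et\'es drapeaux, Pacific J. Math. 116 (1985), 1--6.

\bibitem{BR} A. Borel and R. Remmert, \"Uber kompakte homogene K\"ahlersche Mannigfaltigkeiten, Math. Ann. 145 (1962), 429--439.

\bibitem{CL} G. C\oe ur\'e and J.-J. Loeb, A counterexample to the Serre problem with a bounded domain of $\C^2$ as fiber, Ann. of Math. 122 (1985), 329--334.

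\bibitem{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\overline\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.

\bibitem{DF} K. Diederich and J. E. Forn\ae ss, A smooth pseudoconvex domain without pseudoconvex exhaustion, Manuscripta Math. 39 (1982), 119--123.

\bibitem{DG} F. Docquier and H. Grauert, Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten, Math. Ann. 140 (1960), 94--123.

\bibitem{Fo} J. E. Forn\ae ss, A counterexample for the Levi problem for branched Riemann domains over $\C^n$, Math. Ann. 234 (1978), 275--277.

\bibitem{Fu} R. Fujita, Domaines sans point critique int\'erieur sur l'espace projectif complexe, J. Math. Soc. Japan 15 (1963), 443--473.

\bibitem{GMO} B. Gilligan, C. Miebach and K. Oeljeklaus, Pseudoconvex domains spread over complex homogeneous manifolds, Manuscripta Math. 142 (2013), 35--59.

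\bibitem{Gr} H. Grauert, Bemerkenswerte pseudokonvexe Mannigfaltigkeiten, Math. Z. 81 (1963), 377--391.

\bibitem{H1} A. Hirschowitz, Pseudoconvexit\'e au-dessus d'espaces plus ou moins homog\`enes, Invent. Math. 26 (1974), 303--322.

\bibitem{H2} A. Hirschowitz, Le probl\`eme de L\'evi pour les espaces homog\`enes, Bull. Soc. Math. France 103 (1975), 191--201.

\bibitem{IMS} S. Ivashkovych, C. Miebach and V. Shevchishin, The Levi problem over generalized Hirzebruch manifolds, arXiv:2603.08247.

\bibitem{JP} M. Jarnicki and P. Pflug, {\it Extension of Holomorphic Functions}, de Gruyter, Berlin, 2000.

\bibitem{KLY} K.-T. Kim, N. Levenberg and H. Yamaguchi, Robin functions for complex manifolds and applications, Mem. Amer. Math. Soc. 209 (2011), no. 984; arXiv:0710.1901.

\bibitem{KO} Y. Kusakabe and T. Ohsawa, Holomorphic interpolation and the Levi problem, arXiv:2611.10807.

\bibitem{Mi} D. Michel, Sur les ouverts pseudo-convexes des espaces homog\`enes, C. R. Acad. Sci. Paris S\'er. A 283 (1976), 779--782.

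\bibitem{Na} T. Napier, Convexity properties of coverings of smooth projective varieties, Math. Ann. 286 (1990), 433--479.

\bibitem{Ok} K. Oka, Sur les fonctions analytiques de plusieurs variables IX. Domaines finis sans point critique int\'erieur, Japan. J. Math. 23 (1953), 97--155.

\bibitem{Ri} R. Richberg, Stetige streng pseudokonvexe Funktionen, Math. Ann. 175 (1968), 257--286.

\bibitem{Ta} A. Takeuchi, Domaines pseudoconvexes infinis et la m\'etrique riemannienne dans un espace projectif, J. Math. Soc. Japan 16 (1964), 159--181.

\bibitem{U} T. Ueda, Pseudoconvex domains over Grassmann manifolds, J. Math. Kyoto Univ. 20 (1980), 391--394.

\end{thebibliography}

\end{document}
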